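\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Blow-up in the Sabra and GOY models]{Existence of self-similar solutions and finite time blow-up in the Sabra and GOY shell models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the inviscid and unforced Sabra and GOY shell models of turbulence blow up in finite time from initial data with finitely many nonzero modes. The result holds in an explicit range of parameters, which contains the standard values $\lambda=2$, $\eps=1/2$. The singularity is asymptotically self-similar. Its profile is obtained from self-consistent bounds and the Schauder theorem, with all inequalities verified by hand. We also show that the data leading to blow-up are dense in $H^r$ for $r<1$, and that weak dissipation does not remove the singularity.
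\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Sabra shell model \cite{Sabra}, which is the following infinite system for the complex unknowns $u_n(t)$.
\begin{equation}\label{eq:Sabra}
\begin{cases}
u_n'=i\big(k_{n+1}\bar u_{n+1}u_{n+2}-\eps k_n\bar u_{n-1}u_{n+1}+(1-\eps)k_{n-1}u_{n-2}u_{n-1}\big)\ \ \text{for}\ n\geq1,\\
u_n(t)=0\ \ \text{for}\ n\leq0,\\
u(0)=u^0.
\end{cases}
\end{equation}
The unknown $u_n$ represents the velocity of an ideal fluid at the wavenumber $k_n=\lambda^n$, where $\lambda>1$. In the older Gledzer--Ohkitani--Yamada (GOY) model \cite{Gledzer,OY} the equation reads, up to the choice of the time unit,
\begin{equation}\label{eq:GOY}
u_n'=i\big(k_{n+1}\bar u_{n+1}\bar u_{n+2}-\eps k_n\bar u_{n-1}\bar u_{n+1}-(1-\eps)k_{n-1}\bar u_{n-2}\bar u_{n-1}\big).
\end{equation}
Regular solutions of both systems conserve the energy $\sum|u_n|^2$. For $\eps=1-1/\lambda$ they also conserve the helicity $\sum(-1)^nk_n|u_n|^2$. With $\lambda=2$ and $\eps=1/2$ these are the standard shell models of three-dimensional turbulence, see the review \cite{Biferale}. We denote by $H^r$ the space with the norm $(\sum k_n^{2r}|u_n|^2)^{1/2}$.

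Constantin, Levant and Titi \cite{CLT07} developed for \eqref{eq:Sabra} the counterpart of the basic theory of the Euler equations. They obtained global weak solutions, local well-posedness for regular data, a criterion of Beale--Kato--Majda type, and global regularity for the parameters which model two-dimensional flows. Whether regular solutions can blow up for the three-dimensional parameters was left open.

The numerical evidence for blow-up is strong. Self-similar singularities of shell models go back to Siggia \cite{Siggia} and Nakano \cite{Nakano}. Dombre and Gilson \cite{DG} described them as travelling waves of a rescaled system. For the standard parameters they found that the time scale of the $n$-th shell is $k_n^{-z}$ with $z\approx0.72$. These solutions were further studied, by asymptotic and numerical methods, in \cite{Lvov,Mailybaev,CST}.

Rigorous results are available for other cascade models. Blow-up in the dyadic model is proved in \cite{KP,KZ,Cheskidov}, and recent results on its dissipation thresholds are in \cite{Zhang}. Tao \cite{Tao} designed a cascade with several modes per shell which blows up, and Palasek \cite{Palasek} obtained blow-up in an Obukhov model with super-exponentially separated shells, see also \cite{CDP}. The arguments for the dyadic model use the fact that a nonnegative mode stays nonnegative. In \eqref{eq:Sabra} and \eqref{eq:GOY} each interaction involves three different shells, so a mode can be driven through zero and the energy flux can change its sign. The standard model has no small parameter either. To our knowledge, neither its blow-up nor the existence of the self-similar solution has been proved before.

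Our main result is the following.
\begin{theorem}\label{th:main}
Let
\begin{equation}\label{eq:range}
\lambda\geq2\quad\text{and}\quad0\leq\eps\leq1-\frac1\lambda,
\end{equation}
for instance $\lambda=2$ and $\eps=1/2$. For each of the models \eqref{eq:Sabra} and \eqref{eq:GOY} there exist $u^0$ with finitely many nonzero components and $T<\infty$ such that the solution belongs to every $H^r$ for $t<T$, and $\sup_nk_n|u_n(t)|\to\infty$ as $t\to T$.
\end{theorem}
The self-similar solution is constructed in Theorem \ref{th:profile}. An extended version of Theorem \ref{th:main}, with the asymptotics of the singularity, is given in Theorem \ref{th:extended}.

We start from the idea which Bana\'skiewicz, Kalita and Zgliczy\'nski \cite{BKZ} used to find periodic orbits of the Brusselator system, and which has its origin in the self-consistent bounds of \cite{ZM}. There the orbit comes from the Schauder theorem, applied on a convex set given by bounds on the modes. The bounds on the infinite tail reproduce themselves because the linear part dominates, so only a finite verification remains.

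Our systems are conservative. However, a self-similar solution is a periodic orbit of the rescaled flow, modulo the shift of shells \cite{DG,Mailybaev}, and the rescaling contracts both tails. We can therefore follow the same plan, except that we apply the Schauder theorem to whole orbits and not to their initial points. The new ingredient is the choice of variables. We describe the orbit by the ratios of the time-integrated energy fluxes through consecutive shells. In these variables all modes have the correct sign automatically. The finite verification, done in \cite{BKZ} by rigorous integration, becomes one algebraic inequality, which we use as in the Wa\.zewski principle. Invariant regions given by inequalities between neighboring shells were used for the dyadic model in \cite{BMR}.

We do not prove that our profile is unique or stable, and so we do not identify it with the numerically observed one. The cases $\lambda<2$ and $1-1/\lambda<\eps<1$ are not covered.

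The article is organized as follows. In Section \ref{sec:evolution} we show that a self-similar solution, whose energy is infinite, yields blow-up from finitely supported data. In Section \ref{sec:existence} we construct the self-similar solution. Section \ref{sec:results} contains the resulting theorem on blow-up, also for dissipative models. The algebraic inequalities are proved in Section \ref{sec:algebra}.

\section{Evolution near a self-similar solution}\label{sec:evolution}
In Section \ref{sec:abstract} we formulate an abstract problem, and in Section \ref{sec:models} we put the shell models in this form. The map which advances the solution by a fixed number of shells is studied in Section \ref{sec:renorm}. In Section \ref{sec:perturb} we apply to it the Lyapunov--Perron method. Reducing blow-up to the choice of finitely many parameters is a known strategy, cf. \cite{MZ}.

\subsection{Abstract problem}\label{sec:abstract}
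Let $X=c_0(\Z;\C)$, treated as a real Banach space with the supremum norm $\norm{\cdot}$, and let $(\sigma w)_n=w_{n+1}$. We make two assumptions.
\begin{enumerate}
\item[(A1)] $B(w)_n=b(w_{n-2},\dots,w_{n+2})$, where $b:\C^5\to\C$ is a homogeneous quadratic polynomial in the real and imaginary parts.
\item[(A2)] There exist $\mu>1$ and a continuous $W:[0,\infty)\to\C$ which decays faster than every power, with $W(0)\neq0$, such that
\[
Z_n(t)=\mu^nW(\mu^n(1-t))
\]
satisfies $Z_n'=B(Z)_n$ for all $n\in\Z$ and $t<1$.
\end{enumerate}
Then $Z\in C^1([0,1);X)$, and $(1-t)\norm{Z(t)}$ lies between two positive constants. We write $Z^0=Z(0)$. Fix $\chi\in[1,\mu)$. For $N\in\mathbb N$ and $\delta\in[0,1]$ we consider the problem
\begin{equation}\label{eq:abstract}
w_n'=B(w)_n-\delta\chi^nw_n\ \ \text{for}\ n>-N,\qquad w_n=0\ \ \text{for}\ n\leq-N.
\end{equation}
Let $E(t)$ be the diagonal operator with the entries $e^{-\delta\chi^nt}$ for $n>-N$ and $0$ for $n\leq-N$. The solution with the initial data $w^0\in X$ is defined by
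\begin{equation}\label{eq:Duhamel}
w(t)=E(t)w^0+\int_0^tE(t-s)B(w(s))\,ds.
\end{equation}
In particular the components of $w^0$ with $n\leq-N$ are discarded.

\begin{lemma}\label{lem:local}
Equation \eqref{eq:Duhamel} has a unique maximal solution, continuous with values in $X$. It depends smoothly on $w^0$ and exists as long as its norm stays bounded. If $w^0$ is finitely supported, then for every $c>1$ the quantity $\sup_nc^n|w_n(t)|$ is bounded on compact intervals of existence.
\end{lemma}
\begin{proof}
The map $B$ is bounded and quadratic on $X$, and $E(t)$ is strongly continuous with $\norm{E(t)}\leq1$. The first claims thus follow from the Banach fixed point theorem. For the last one use $|B(w)_n|\leq C\norm w\max_{|j-n|\leq2}|w_j|$, apply the Gronwall lemma to $\sup_n\min\{c^n,M\}|w_n|$, and let $M\to\infty$.
\end{proof}

\subsection{The Sabra and GOY systems}\label{sec:models}
In the variables $k_nu_n$ the coefficients of \eqref{eq:Sabra} and \eqref{eq:GOY} do not depend on $n$, so (A1) holds. Put $a=1-\eps$. The substitutions $k_nu_n=-iw_n$ in \eqref{eq:Sabra} and $k_nu_n=iw_n$ in \eqref{eq:GOY}, with real $w_n$, both lead to
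\begin{equation}\label{eq:real}
w_n'=a\lambda^2w_{n-2}w_{n-1}+\eps w_{n-1}w_{n+1}-\lambda^{-2}w_{n+1}w_{n+2}.
\end{equation}
The sequence $\mu^nW(\mu^n(1-t))$ solves \eqref{eq:real} if
\begin{equation}\label{eq:profile}
-W'(\tau)=\frac{a\lambda^2}{\mu^3}W\Big(\frac\tau{\mu^2}\Big)W\Big(\frac\tau\mu\Big)+\eps W\Big(\frac\tau\mu\Big)W(\mu\tau)-\frac{\mu^3}{\lambda^2}W(\mu\tau)W(\mu^2\tau).
\end{equation}
Hence a rapidly decaying real solution of \eqref{eq:profile} with $W(0)\neq0$, multiplied by $-i$ or by $i$, gives (A2) for the two models.

\subsection{Renormalization map}\label{sec:renorm}
Let $\varphi_t$ be the local flow of $w'=B(w)$ on $X$, and let $h_q=1-\mu^{-q}$. The role of the Poincar\'e map is played by
\[
\mathcal P(w)=\mu^{-1}\sigma\varphi_{h_1}(w).
\]
By (A2) we have $\mathcal P(Z^0)=Z^0$. As $B$ is quadratic and commutes with $\sigma$, the iterates are $\mathcal P^q=\mu^{-q}\sigma^q\varphi_{h_q}$. Let $A=D\mathcal P(Z^0)$.

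The operator $DB(Z(t))$ is a band matrix whose entries tend to zero as $|n|\to\infty$. It is therefore a norm limit of finite matrices, uniformly for $t\in[0,h_q]$. By the variational equation $D\varphi_{h_1}(Z^0)-I$ is compact, whence
\begin{equation}\label{eq:compact}
A=\mu^{-1}\sigma+\text{a compact operator}.
\end{equation}
This formula takes the place of dissipativity. For the problem \eqref{eq:abstract} we define $\mathcal P_{q,N,\delta}(w^0)=\mu^{-q}\sigma^qw(h_q)$.

\begin{lemma}\label{lem:step}
For every $q\geq1$ there exist $r_q,C_q>0$ with the following property. If
\[
d:=\norm{w^0-Z^0}+\mu^{-N}+\delta\leq2r_q,
\]
then the solution of \eqref{eq:Duhamel} exists on $[0,h_q]$, and
\begin{equation}\label{eq:step}
\sup_{t\in[0,h_q]}\norm{w(t)-Z(t)}\leq C_qd,\qquad\norm{D\mathcal P_{q,N,\delta}(w^0)-A^q}\leq2\mu^{-q}.
\end{equation}
\end{lemma}
\begin{proof}
For $t\leq1$ we have $\norm{(E(t)-I)f}\leq\sup_{n\leq-N}|f_n|+\delta\sup_n\chi^n|f_n|$. For $f=Z^0$, and for $f=B(Z(s))$ with $s\in[0,h_q]$, this is at most $C(\mu^{-N}+\delta)$. We subtract $Z(t)=Z^0+\int_0^tB(Z)\,ds$ from \eqref{eq:Duhamel}. The Gronwall lemma then gives the existence and the first estimate.

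Write the derivative of $w(t)$ with respect to $w^0$ as $E(t)+V(t)$. Then
\[
V(t)=\int_0^tE(t-s)DB(w(s))\big(E(s)+V(s)\big)\,ds.
\]
The operator $V_0(t)=D\varphi_t(Z^0)-I$ solves the same equation with $I$ and $Z$ in place of $E$ and $w$. As $d\to0$, each diagonal entry of $E$ tends to $1$. By the approximation with finite matrices, both $E(t-s)DB(w(s))$ and $E(t-s)DB(w(s))E(s)$ tend to $DB(Z(s))$ in norm, uniformly in $s$ and $t$. So $V(h_q)\to V_0(h_q)$ in norm. Since $\norm{E(h_q)-I}\leq1$, the second estimate holds for small $d$.
\end{proof}

\subsection{Evolution of perturbations}\label{sec:perturb}
\begin{theorem}\label{th:abstract}
Assume (A1) and (A2). There exist $\eta,C>0$, $\vartheta\in(0,1)$, and a finite dimensional space $Y$ of finitely supported sequences with the following property. If $d=\norm{w^0-Z^0}+\mu^{-N}+\delta\leq\eta$, then for some $f\in Y$ with $\norm f\leq1$ the solution of \eqref{eq:abstract} with the data $w^0+f$ exists on $[0,1)$ and satisfies
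\begin{align}
\norm{w(t)-Z(t)}&\leq Cd\,(1-t)^{\vartheta-1},\label{eq:est1}\\
|w_n(t)-Z_n(t)|&\leq C\mu^{(1-\vartheta/2)n}\quad\text{for}\ n\geq0.\label{eq:est2}
\end{align}
Moreover, every $w_n(t)$ has a limit as $t\to1$.
\end{theorem}
\begin{proof}
By \eqref{eq:compact}, outside the disc of radius $1/\mu$ the spectrum of $A$ consists of isolated eigenvalues of finite multiplicity. Choose $\gamma=\mu^{-\vartheta}\in(\chi/\mu,1)$ which is not the modulus of an eigenvalue. Let $\Pi$ be the spectral projection for the eigenvalues of modulus larger than $\gamma$. It has finite rank, and for some $\gamma_-<\gamma<\gamma_+$
\begin{equation}\label{eq:dich}
\norm{A^j(I-\Pi)}\leq C\gamma_-^j,\qquad\norm{A^{-j}\Pi}\leq C\gamma_+^{-j}\qquad\text{for}\ j\geq0,
\end{equation}
where the inverse is taken on $\Pi X$. Finitely supported sequences are dense in $X$. Hence there is a linear map $J$ from $\Pi X$ into such sequences with $\Pi J=I$. We set $Y=J\Pi X$.

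If $w$ solves \eqref{eq:abstract}, then $\mu^{-qj}\sigma^{qj}w(h_{qj}+\mu^{-qj}t)$ solves it with the parameters $N_j=N+qj$ and $\delta_j=\delta(\chi/\mu)^{qj}$. We therefore look for an orbit $Z^0+e_j$ of the maps $\mathcal P_{q,N_j,\delta_j}$, that is for a solution of
\begin{equation}\label{eq:orbit}
e_{j+1}=A^qe_j+G_j(e_j),\qquad G_j(e)=\mathcal P_{q,N_j,\delta_j}(Z^0+e)-Z^0-A^qe.
\end{equation}
Let $d\leq r_q$. By Lemma \ref{lem:step} we have $\norm{G_j(0)}\leq C_qd\gamma^{qj}$, and $G_j$ has the Lipschitz constant $2\mu^{-q}$ on the ball of radius $r_q$. Put $e^*=w^0-Z^0$. On the set of sequences with $\sup_j\gamma^{-qj}\norm{e_j}\leq r_q$ consider the equations
\begin{align*}
p_j&=-\sum_{l\geq j}A^{q(j-l-1)}\Pi G_l(e_l),\qquad f=J(p_0-\Pi e^*),\\
e_j&=p_j+A^{qj}(I-\Pi)(e^*+f)+\sum_{l<j}A^{q(j-l-1)}(I-\Pi)G_l(e_l).
\end{align*}
By \eqref{eq:dich}, the right-hand side of the last equation is Lipschitz in the weighted norm, with the constant $C_0(\gamma\mu)^{-q}$, where $C_0$ does not depend on $q$. We fix $q$ so that this constant is at most $1/2$. At the zero sequence the right-hand side has norm at most $Cd$. So for small $\eta$ there is a fixed point with $\norm{e_j}\leq Cd\gamma^{qj}$ and $\norm f\leq Cd\leq1$. It satisfies \eqref{eq:orbit} and $e_0=e^*+f$. The first bound in \eqref{eq:step}, used on each interval $[h_{qj},h_{q(j+1)}]$, gives \eqref{eq:est1}.

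To prove \eqref{eq:est2}, put $\omega_n=\max\{1,\mu^n\}$ and $\Gamma(t)=\sup_{s\leq t}\sup_n|w_n(s)|/\omega_n$. The function $\Gamma$ is continuous, and $|w_n'|\leq C(\Gamma^2+\Gamma)\omega_n^2$. Let $\tau_0\in(0,1)$. We use \eqref{eq:est1} up to the time $1-\tau_0/\omega_n$, and the bound on $w_n'$ afterwards. This yields
\[
\Gamma\leq\sup|W|+Cd/\tau_0+C\tau_0(\Gamma^2+\Gamma).
\]
We also have $\Gamma(0)\leq\sup|W|+Cd$. If first $\tau_0$ and then $\eta$ are chosen small, $\Gamma$ cannot reach the value $\sup|W|+2$. Hence $|w_n'|+|Z_n'|\leq C\omega_n^2$ on $[0,1)$, and the limits exist. Finally, we use \eqref{eq:est1} for $1-t\geq\mu^{-(1+\vartheta/2)n}$, and the bound on the derivatives for the remaining times. This gives \eqref{eq:est2}.
\end{proof}

\section{Proof of self-similar solution existence}\label{sec:existence}
In this section we verify (A2).
\begin{theorem}\label{th:profile}
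Assume \eqref{eq:range}. There exist $\mu\in(10/9,\lambda)$ and a continuous function $W:[0,\infty)\to(0,\infty)$ which solves \eqref{eq:profile} and satisfies $W(\tau)\leq C\exp(-c\tau^{s})$ for some $C,c,s>0$.
\end{theorem}
We write $\beta=\eps/a$. Then $a(1+\beta)=1$, and \eqref{eq:range} means that $\lambda\geq2$ and $0\leq\beta\leq\lambda-1$.

\subsection{Overview of the proof}
Our variables are motivated as follows. If $w$ solves \eqref{eq:real}, put $v_n=w_n/k_n$ and $M_n(t)=2\int_{-\infty}^tk_nv_{n-1}v_nv_{n+1}\,ds$. For a solution which vanishes rapidly as $t\to-\infty$ the energy balance of the $n$-th shell is
\[
v_n^2=aM_{n-1}+\eps M_n-M_{n+1}.
\]
In the self-similar case $M_n$ is a multiple of $\rho^nm(\xi)$, where $\rho=\mu^2/\lambda^2$ and $\xi=n+\log_\mu(1-t)$. If $m$ is positive and decreasing and $\rho<1$, then the right-hand side above is positive. So we take $y=-m'/m>0$ as the unknown.

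In Section \ref{sec:repr} we reduce \eqref{eq:profile} to a relation $y(\xi+1)=R(\xi)y(\xi)$, where $R$ depends on $y$. In Section \ref{sec:map} we cut $R$ off from below and from above, and we find $y$ and $\mu$ together by the Schauder theorem. In Section \ref{sec:crossing} we show that neither cutoff is active at the fixed point.

\subsection{Representation of the profile}\label{sec:repr}
For $s,s'\in(0,49/50]$ define
\[
F(s,s')=1+\beta s-(1+\beta)ss',\qquad\kappa(s,s')=\Big(\frac{F(s,s')}{1+\beta s}\Big)^{1/2}=\Big(1-\frac{(1+\beta)ss'}{1+\beta s}\Big)^{1/2}.
\]
We have $1/50\leq F\leq1+\beta$ and $\kappa\leq1$, and $\kappa$ decreases in each argument. Given $\ell>0$ and numbers $x_j\in(0,49/50]$, we put $\kappa_j=\kappa(x_{j+1},x_{j+2})$ and
\begin{equation}\label{eq:PQR}
P=\ell\Big(\frac{x_{-2}x_{-1}}{x_0}\Big)^{1/2},\quad
Q=P\Big(\frac{1+\beta x_1}{F(x_{-2},x_{-1})}\Big)^{1/2},\quad
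R=\kappa_0Q=P\Big(\frac{F(x_1,x_2)}{F(x_{-2},x_{-1})}\Big)^{1/2}.
\end{equation}
In the rest of this section a subscript of a function of $\xi$ denotes a shift, for example $x_j=x(\xi+j)$. Given $\mu>1$, $\rho\in(0,49/50]$ and a continuous $y:\R\to(0,\infty)$, we set
\begin{equation}\label{eq:x}
\ell=\frac\mu{\sqrt\rho},\qquad x(\xi)=\rho\exp\Big(-\int_\xi^{\xi+1}y\Big).
\end{equation}
Then $P$, $Q$ and $R$ become $C^1$ functions of $\xi$.

\begin{lemma}\label{lem:repr}
Assume that $\mu^{-\xi}y(\xi)\to1$ as $\xi\to-\infty$, and that $y_1=Ry_0$ and $R\geq10/9$ on $\R$. Then \eqref{eq:profile}, with $\ell$ in place of $\lambda$, has a solution $W$ which is continuous and positive on $[0,\infty)$ and decays as in Theorem \ref{th:profile}. If moreover $\ell\geq\lambda$, then $\rho^2\leq16/17$.
\end{lemma}
\begin{proof}
Put $m(\xi)=\exp(-\int_{-\infty}^\xi y)$ and $g=-m'=ym$, so that $x_0=\rho m_1/m_0$. Define $U>0$ by
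\begin{equation}\label{eq:U}
U^2=a\rho^{-1}m_{-1}+\eps m_0-\rho m_1=a\rho^{-1}m_{-1}F(x_{-1},x_0).
\end{equation}
For $\xi\geq0$ we have $y(\xi)\geq c(10/9)^\xi$, and hence $m+U\leq C\exp(-c(10/9)^\xi)$. From $y_1=Ry_0$ we obtain
\[
\Big(\frac{g_1}{g_0}\Big)^2=\frac{R^2x_0^2}{\rho^2}=\frac{\ell^2x_{-2}x_{-1}x_0}{\rho^2}\,\frac{F(x_1,x_2)}{F(x_{-2},x_{-1})}=\mu^2\frac{m_1F(x_1,x_2)}{m_{-2}F(x_{-2},x_{-1})}=\mu^2\frac{U_2^2}{U_{-1}^2}.
\]
So the function $g/(\mu^\xi U_{-1}U_0U_1)$ has period one. It has a positive limit at $-\infty$, and thus it equals a constant $2c_*>0$. We differentiate \eqref{eq:U} and divide by $2U$, which gives
\begin{equation}\label{eq:Uprime}
-U'=c_*\mu^\xi\Big(\frac a{\rho\mu}U_{-2}U_{-1}+\eps U_{-1}U_1-\rho\mu\,U_1U_2\Big).
\end{equation}
As $\rho\mu=\mu^3/\ell^2$, the function defined by $W(\mu^\xi)=c_*U(\xi)/\log\mu$ has the required properties.

Let $I_1=\int_\R\mu^\xi U_0U_1\,d\xi$ and $I_2=\int_\R\mu^\xi U_{-1}U_1\,d\xi$. Since $\int_\R g=1$ and $U^2\leq1/\rho$, both $c_*I_1$ and $c_*I_2$ are at least $\sqrt\rho/2$. If $\ell\geq\lambda$, then $a\mu/\rho-\rho\geq a\lambda-1\geq0$. Integration of \eqref{eq:Uprime} over $\R$ yields
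\[
U(-\infty)=\Big(\frac{a\mu}\rho-\rho\Big)c_*I_1+\eps c_*I_2\geq(a\lambda-1+\eps)\frac{\sqrt\rho}2=a(\lambda-1)\frac{\sqrt\rho}2\geq\frac{\sqrt\rho}4.
\]
On the other hand $U(-\infty)^2=a/\rho+\eps-\rho\leq1/\rho-\rho$. Therefore $\rho^2\leq16/17$.
\end{proof}

\subsection{Defining a map and constructing an invariant set}\label{sec:map}
From now on $\rho$ depends on $\mu$ through
\[
\rho=\min\{\mu^2/\lambda^2,\,49/50\}.
\]
Thus $\ell\geq\lambda$, with equality if $\rho<49/50$. In particular Lemmas \ref{lem:floor} and \ref{lem:cross} apply. Put $\Lambda=3\sqrt{50(1+\beta)}$, so that $3/\Lambda\leq R/P\leq\Lambda/3$. We replace $R$ with
\begin{equation}\label{eq:S}
S=\max\Big\{1,\ \frac43\kappa_0,\ R\min\Big\{1,\frac\Lambda P\Big\}\Big\}\in[1,\Lambda^2].
\end{equation}

If all $x_j$ equal $\rho$, then $P=R=\mu$ and $Q=\mu/\kappa(\rho,\rho)$. The function $\mu\mapsto\mu-\frac43\kappa(\rho,\rho)$ is increasing and has a unique zero $\mu_*\in(0,4/3]$. By Lemma \ref{lem:floor}, applied to $x_j=\rho$, we have $\mu_*>10/9$. Consequently
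\begin{equation}\label{eq:const}
S=\mu\quad\text{if}\ \mu\in[\mu_*,\Lambda]\ \text{and all}\ x_j\ \text{equal}\ \rho.
\end{equation}

We write $y(\xi)=\mu^\xi e^{\psi(\xi)}$. Let $b_0=2\log\Lambda$. For $L>0$ define
\[
\mathcal K=\big\{(\psi,\mu)\in C(\R)\times[\mu_*,\Lambda]:\ |\psi(\xi)|\leq1+b_0(\xi+L)_+\ \text{for every}\ \xi\big\}.
\]
This set is convex, and it is closed for the norm $\sup_\xi e^{-|\xi|}|\psi(\xi)|+|\mu|$. On $\mathcal K$ this norm induces the locally uniform convergence. The quantities
\[
\theta_-=\int_\R e^{-|\xi|}\Big(\frac43-Q\Big)_+d\xi,\qquad\theta_+=\int_\R e^{-|\xi|}\min\{1,(P-\Lambda)_+\}\,d\xi
\]
detect whether the cutoffs are active. We define $\mathcal T(\psi,\mu)=(\tilde\psi,\tilde\mu)$, where
\[
\tilde\psi(\xi)=\sum_{j=1}^\infty\log\frac{S(\xi-j)}\mu,
\]
and $\tilde\mu$ is the point of $[\mu_*,\Lambda]$ nearest to $\mu+\theta_--\theta_+$.

\begin{lemma}\label{lem:Schauder}
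For large $L$ the map $\mathcal T$ has a fixed point in $\mathcal K$. At this point $y_1=Sy_0$ on $\R$, and $\mu^{-\xi}y(\xi)\to1$ as $\xi\to-\infty$.
\end{lemma}
\begin{proof}
The quantity $\log S$ is a globally Lipschitz function of $\log x_{-2},\dots,\log x_2$, uniformly in $\mu$. Hence \eqref{eq:x} and \eqref{eq:const} give, almost everywhere,
\begin{equation}\label{eq:Lip}
\Big|\log\frac{S(\xi)}\mu\Big|+|(\log S)'(\xi)|\leq C\max_{[\xi-2,\xi+3]}y.
\end{equation}
For $(\psi,\mu)\in\mathcal K$ and $\xi\leq-L$ the right-hand side is at most $C_1\mu_*^\xi$, where $C_1=C\Lambda^3e^{1+3b_0}$ does not depend on $L$. We fix $L$ such that $C_1\mu_*^{-L}\leq1-1/\mu_*$. Then the terms of $\tilde\psi(\xi)$ with $\xi-j\leq-L$ contribute at most $1$ in absolute value. There are at most $(\xi+L)_+$ other terms, and each is bounded by $b_0$. So $\mathcal T(\mathcal K)\subset\mathcal K$.

The series converges uniformly on $\mathcal K$ for $\xi$ in bounded sets, and $\theta_\pm$ are continuous by dominated convergence. Thus $\mathcal T$ is continuous. By \eqref{eq:Lip} the functions $\tilde\psi$ are uniformly Lipschitz on bounded sets, so $\mathcal T(\mathcal K)$ is relatively compact. The Schauder theorem gives a fixed point. It satisfies $\psi(\xi+1)-\psi(\xi)=\log(S(\xi)/\mu)$ and $\psi(-\infty)=0$, as required.
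\end{proof}

\subsection{Crossing the boundary}\label{sec:crossing}
\begin{lemma}\label{lem:inactive}
At the fixed point from Lemma \ref{lem:Schauder} we have $Q\geq4/3$ and $P\leq\Lambda$ on $\R$.
\end{lemma}
\begin{proof}
We have $(\log x)'=-(y_1-y_0)$. Since $S\geq1$, the function $x$ is nonincreasing. So the results of Section \ref{sec:algebra} apply at every $\xi$.

We begin with the upper cutoff. There holds
\begin{equation}\label{eq:Pprime}
(\log P^2)'=y_1-2y_0+y_{-2}>(S-2)y_0.
\end{equation}
If $P\geq\Lambda$ at some point, then $S\geq3$ and $P'>0$ there. Hence $P>\Lambda$ at all later points.

For the lower cutoff, note that the derivatives of $\log(ss'/F(s,s'))$ with respect to $\log s$ and $\log s'$ are $1/F$ and $(1+\beta s)/F$. Therefore
\begin{equation}\label{eq:Qprime}
\begin{split}
-(\log Q^2)'&=\frac{(y_{-1}-y_{-2})+(1+\beta x_{-2})(y_0-y_{-1})}{F(x_{-2},x_{-1})}-(y_1-y_0)+\frac{\beta x_1}{1+\beta x_1}(y_2-y_1)\\
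&=y_0D,
\end{split}
\end{equation}
where $D$ is given by \eqref{eq:D} with $S_j=S(\xi+j)=y_{j+1}/y_j$. By \eqref{eq:S} we always have $S_j\geq\frac43\kappa_j$. Suppose that $Q\leq4/3$ at some point. Then $R\leq\frac43\kappa_0$, and Lemma \ref{lem:floor} shows that $S_0=\frac43\kappa_0$. By Lemma \ref{lem:cross} we have $Q'<0$ there. Hence $Q<4/3$ at all later points.

If $P\geq\Lambda$, then $Q\geq R\geq3$. So the two cases exclude each other, and at most one of the numbers $\theta_\pm$ is positive.

Suppose that $\theta_->0$. Then $\theta_+=0$, and $\tilde\mu=\mu$ forces $\mu=\Lambda$. As $\xi\to-\infty$ we have $x\to\rho$, so $P\to\Lambda$ and $S\to\Lambda>2$. By \eqref{eq:Pprime} the function $P$ is strictly increasing near $-\infty$. Thus $P>\Lambda$ there, which contradicts $\theta_+=0$.

Suppose that $\theta_+>0$. Then $\theta_-=0$ and $\mu=\mu_*$. As $\xi\to-\infty$ we have $x\to\rho$, $Q\to4/3$ and $S\to\frac43\kappa(\rho,\rho)$. By Lemma \ref{lem:cross}, applied to these limits, $D$ tends to a positive number. By \eqref{eq:Qprime} the function $Q$ is strictly decreasing near $-\infty$. Thus $Q<4/3$ there, which contradicts $\theta_-=0$.

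We conclude that $\theta_-=\theta_+=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Take the fixed point from Lemma \ref{lem:Schauder}. By Lemma \ref{lem:inactive} we have $R\geq\frac43\kappa_0$ and $P\leq\Lambda$. Lemma \ref{lem:floor} then gives $R>10/9$, and so $S=R$. The assumptions of Lemma \ref{lem:repr} hold, with $\ell\geq\lambda$. It follows that $\rho^2\leq16/17<(49/50)^2$. Hence $\ell=\lambda$, the function $W$ solves \eqref{eq:profile}, and $10/9<\mu_*\leq\mu=\lambda\sqrt\rho<\lambda$.
\end{proof}

\section{Results for the inviscid and weakly dissipative models}\label{sec:results}
We now allow the additional term $-\nu k_n^{2\alpha}u_n$, with $\nu,\alpha\geq0$, on the right-hand sides of \eqref{eq:Sabra} and \eqref{eq:GOY}. The inviscid case is $\nu=\alpha=0$. Let $\mu$ and $W$ be given by Theorem \ref{th:profile}, and put $z=\log\mu/\log\lambda\in(0,1)$. The following result contains Theorem \ref{th:main}.

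\begin{theorem}\label{th:extended}
Assume \eqref{eq:range} and $2\alpha<z$. The latter holds in particular if $\lambda^{2\alpha}\leq10/9$. Let $r<1-2\alpha$ and $T_0>0$. For each of the two models, every nonempty open subset of $H^r$ contains a finitely supported $u^0$ whose solution has the following properties, for some $T\in(0,T_0)$ and $N\in\mathbb N$.
\begin{enumerate}
\item For $t<T$ the solution belongs to $H^s$ for every $s$.
\item For $t$ close to $T$ the quantity $(T-t)\sup_nk_n|u_n(t)|$ lies between two positive constants.
\item As $n\to\infty$ we have, uniformly in $t\in[0,T)$,
\[
k_nu_n(t)=\mp\frac iT\mu^{n-N}\Big(W\big(\mu^{n-N}(1-t/T)\big)+o(1)\Big),
\]
with the minus sign for the Sabra model and the plus sign for the GOY model.
\item The limits $u_n(T)$ exist, and $k_n^{1-z}|u_n(T)|$ tends to a positive constant. In particular $\norm{u(t)}_{H^s}\to\infty$ as $t\to T$ for every $s\geq1-z$.
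\end{enumerate}
\end{theorem}
\begin{proof}
By Section \ref{sec:models} and Theorem \ref{th:profile}, assumptions (A1) and (A2) hold with the profile $\mp iW$. We have $\chi:=\lambda^{2\alpha}\in[1,\mu)$. Take $\eta$ and $Y$ from Theorem \ref{th:abstract}. Fix a finitely supported $Z^*$ with $\norm{Z^*-Z^0}\leq\eta/2$, and a finitely supported $u^*$ in the given open set, extended by zero to $n\leq0$.

Choose $p\in(2\alpha,1-r)$ and put $T=k_N^{-p}$. The change of variables
\[
w_n(t)=Tk_{n+N}u_{n+N}(Tt)
\]
transforms the model into \eqref{eq:abstract} with $\delta=\nu k_N^{2\alpha-p}$. Let $w^0_n=Z^*_n+Tk_{n+N}u^*_{n+N}$. For large $N$ we have $T<T_0$ and $\norm{w^0-Z^0}+\mu^{-N}+\delta\leq\eta$, and $Z^*$ and all elements of $Y$ vanish for $n\leq-N$. Theorem \ref{th:abstract} provides $f\in Y$, and the corresponding data are
\[
u^0_n=u^*_n+\frac{(Z^*+f)_{n-N}}{Tk_n}.
\]
The sequence $Z^*+f$ is bounded and supported in a fixed finite set, independently of $N$. So $\norm{u^0-u^*}_{H^r}\leq Ck_N^{r-1+p}\to0$, and $u^0$ lies in the open set for large $N$.

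Assertion (1) follows from Lemma \ref{lem:local}, assertion (2) from \eqref{eq:est1}, and assertion (3) from \eqref{eq:est2}. To get (4), let $t\to T$ in (3), and use $W(0)>0$, $\mu^n=k_n^z$ and the Fatou lemma.
\end{proof}

In the inviscid case the restriction $r<1$ is sharp, since by the proof of Lemma \ref{lem:local} the time of existence is at least $c/\norm{u^0}_{H^1}$. Some restriction on $\alpha$ is also necessary, since for $\alpha=1$ and $\nu>0$ the Sabra model is globally regular \cite{CLT06}.

\section{Algebra}\label{sec:algebra}
Here we prove the two inequalities used in Section \ref{sec:existence}. We assume that
\[
\ell\geq2,\qquad0\leq\beta\leq\ell-1,\qquad\frac{49}{50}\geq x_{-2}\geq x_{-1}\geq\dots\geq x_3>0,
\]
and that $\kappa_j$, $Q$, $R$ are defined as in \eqref{eq:PQR}. We write
\[
K=\kappa_{-3},\qquad v=\frac{x_{-2}}{1+\beta x_{-2}},\qquad\zeta=\frac{x_1}{1+\beta x_1},\qquad\bar\beta=\min\{\beta,1\}.
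\]
Then $K\leq\kappa_{-2}\leq\dots\leq\kappa_1\leq1$ and $\zeta\leq v$. The assumptions on $\ell$ and $\beta$ imply
\begin{equation}\label{eq:par}
\frac\beta{\ell^2}\leq\frac{\bar\beta}4,\qquad\frac{1+\beta}{\ell^4}\leq\frac18.
\end{equation}
Since $F(x_{-2},x_{-1})=(1+\beta x_{-2})K^2$ and $x_{-1}\geq x_0$, we also have
\begin{equation}\label{eq:KQ}
K^2Q^2\geq\ell^2v(1+\beta x_1).
\end{equation}

\begin{lemma}\label{lem:floor}
If $KQ\leq10/9$, then $K>5/6$. Consequently $\max\{\frac43\kappa_0,R\}>10/9$.
\end{lemma}
\begin{proof}
By \eqref{eq:KQ} we have $\ell^2v\leq100/81$. Using $x_{-1}\leq x_{-2}=v/(1-\beta v)$ and \eqref{eq:par}, we get
\[
1-K^2=(1+\beta)vx_{-1}\leq\frac{(1+\beta)v^2}{1-\beta v}\leq\frac{\frac18\left(\frac{100}{81}\right)^2}{1-\frac{25}{81}}=\frac{625}{2268}<\frac{11}{36}.
\]
For the second claim, suppose that $R\leq10/9$. Then $KQ\leq\kappa_0Q\leq10/9$, and so $\frac43\kappa_0\geq\frac43K>10/9$.
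\end{proof}

The next lemma shows that the level $Q=4/3$ can be crossed in one direction only.

\begin{lemma}\label{lem:cross}
Assume that $Q\leq4/3$, that $S_0=\frac43\kappa_0$, and that $S_j\geq\frac43\kappa_j$ for $j\in\{-2,-1,1\}$. Then
\begin{equation}\label{eq:D}
D:=\frac1{K^2}\Big(1-\frac{\beta v}{S_{-1}}-\frac{1-\beta v}{S_{-1}S_{-2}}\Big)-(S_0-1)+\beta\zeta S_0(S_1-1)>0.
\end{equation}
\end{lemma}
\begin{proof}
If $K\leq5/6$, then $KQ\leq10/9$, contrary to Lemma \ref{lem:floor}. So $5/6<K\leq1$. From \eqref{eq:par} and \eqref{eq:KQ} we obtain
\begin{equation}\label{eq:v}
v(1+\beta x_1)\leq\frac49K^2,\qquad\zeta\leq\frac49,\qquad\beta\zeta\leq\beta v\leq\frac49\bar\beta K^2.
\end{equation}

We first estimate the last two terms of $D$. We have $S_1\geq S_0$ and $S_0\in(1,4/3]$. As $\beta\zeta\leq4/9$, the function $s\mapsto(s-1)(1-\beta\zeta s)$ increases on $[1,4/3]$. Hence
\begin{equation}\label{eq:last}
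(S_0-1)-\beta\zeta S_0(S_1-1)\leq(S_0-1)(1-\beta\zeta S_0)\leq\frac13-\frac49\beta\zeta.
\end{equation}

Next, since $S_{-1}\geq\frac43\kappa_{-1}$ and $S_{-2}\geq\frac43K$,
\[
\frac{\beta v}{S_{-1}}+\frac{1-\beta v}{S_{-1}S_{-2}}\leq\frac G{\kappa_{-1}},\qquad\text{where}\quad G=\frac34\Big(\beta v+\frac{3(1-\beta v)}{4K}\Big).
\]
From $3/4<K\leq1$ and \eqref{eq:v} we get
\[
G\leq\frac34\qquad\text{and}\qquad G\leq\frac9{16K}+\frac3{16}\beta v\leq\frac9{16K}+\frac{\bar\beta K^2}{12}.
\]
Moreover $\kappa_{-1}(1+\kappa_{-1})>55/36>3/2$, and
\[
1-\kappa_{-1}^2=\frac{(1+\beta)x_0x_1}{1+\beta x_0}\leq(1+\beta)vx_1=(1+\beta)\zeta\,v(1+\beta x_1)\leq\frac49K^2(1+\beta)\zeta.
\]
Therefore
\begin{equation}\label{eq:first}
\frac G{\kappa_{-1}}=G+G\,\frac{1-\kappa_{-1}^2}{\kappa_{-1}(1+\kappa_{-1})}\leq\frac9{16K}+\frac{\bar\beta K^2}{12}+\frac29K^2(1+\beta)\zeta.
\end{equation}

We combine \eqref{eq:last} and \eqref{eq:first}, and we use $(1-\beta)\zeta\leq\frac49(1-\bar\beta)$ together with $\frac1{12}<\frac8{81}$. This gives
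\[
K^2D\geq1-\frac9{16K}-K^2\Big(\frac13+\frac{\bar\beta}{12}+\frac29(1-\beta)\zeta\Big)\geq1-\frac9{16K}-\frac{35}{81}K^2.
\]
The right-hand side is concave in $K$. It equals $\frac{13}{40}-\frac{875}{2916}>0$ at $K=5/6$, and $\frac7{1296}>0$ at $K=1$. So it is positive on $[5/6,1]$.
\end{proof}

\end{document}
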